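\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title[Continuity of the phase transition for activated random walk]{Continuity of the phase transition\\ for activated random walk on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In activated random walk on $\Z$, particles perform independent simple random walks, fall asleep at rate $\lambda$ when alone, and wake on contact. The system fixates below a critical density $\rho_c$ and stays active above it. We prove that this transition is continuous for every $\lambda\in(0,\infty)$: the long-run density of active particles tends to zero as the particle density decreases to $\rho_c$, uniformly over translation-ergodic initial distributions. In particular, no active translation-ergodic stationary distribution has density $\rho_c$. The proof finds, at arbitrarily large scales, random barriers at which the odometer must wait, and shows that each such scale reduces its speed by a definite amount. It starts from the decomposition of the odometer into a potential and a martingale which \citet{BP} used for the parking model.
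\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

Put a random number of particles at each site of $\Z$, and fix $\lambda\in(0,\infty)$. Each \textbf{active} particle jumps at rate one to a uniformly chosen neighbor. An active particle which is alone at its site falls \textbf{asleep} at rate $\lambda$, and then stays in place until another particle arrives. This is activated random walk. The limit $\lambda=\infty$ is the particle--hole model, a version of parking in which every site has one spot.

The \textbf{odometer} $U_t(x)$ is the number of jumps made from $x$ by time $t$. If $A_t(x)$ is the number of active particles at $x$, then $\E U_t(0)=\int_0^t\E A_s(0)\,ds$. There is a critical density $\rho_c=\rho_c(\lambda)\in(0,1)$ with the following property \citep{RS,RSZ,HRR}. From a translation-ergodic configuration of active particles with density $\rho$, the odometer stays bounded at each site if $\rho<\rho_c$ and tends to infinity if $\rho>\rho_c$.

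The order parameter of this transition is the density of active particles, or equivalently the speed of the odometer. It is predicted to vanish continuously at $\rho_c$; see \citet{DRS} and \citet[Section~1]{Rolla}. Every prediction about the critical exponents of the activity presupposes this. At $\lambda=\infty$, \citet{BP} find the rate at which the activity decays at the critical density. There a particle which settles never moves again. At finite $\lambda$ each active particle wakes others, and one has to exclude that this feedback sustains a positive level of activity all the way down to $\rho_c$. We exclude it for every $\lambda$.

\subsection{Continuity}

The initial configuration below may contain both active and sleeping particles.

\begin{theorem}[Continuity of the phase transition]\label{thm:main}
Let $\lambda\in(0,\infty)$. For every $\eps>0$ there is $\delta>0$ such that, for every translation-ergodic initial distribution on $\Z$ with density at most $\rho_c+\delta$,
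\begin{equation}\label{eq:main}
	\limsup_{t\to\infty}\frac1t\int_0^t\E A_s(0)\,ds\leq\eps\,.
\end{equation}
\end{theorem}

For a stationary distribution the average in \eqref{eq:main} does not depend on $t$, which gives the following.

\begin{corollary}[The critical density]\label{cor:critical}
Let $\lambda\in(0,\infty)$.
\begin{enumerate}
	\item From any translation-ergodic distribution of density $\rho_c$, we have $\E U_t(0)=o(t)$.
	\item A translation-ergodic stationary distribution of density $\rho_c$ has no active particles.
	\item If $\mu_k$ are translation-ergodic stationary distributions whose densities tend to $\rho_c$, then the density of active particles under $\mu_k$ tends to zero.
\end{enumerate}
\end{corollary}

The proof gives no rate for $\delta$ in terms of $\eps$, so it does not bound the order-parameter exponent. It is also specific to dimension one.

\subsection{Outline and proof overview}

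We view the odometer as an interface which rises through a fixed random environment. Certain integer functions, called stable odometers, are barriers: the interface cannot cross one in an interval until it has crossed it at an endpoint. Section~\ref{sec:model} sets this up. It also shows how to \emph{level} an arbitrary configuration into an evenly spread one, at the cost of a martingale error.

The basic scale is the height $Z(n)$ of a typical barrier over an interval of length $n$ at density $\rho_c$. It is predicted to be of order $n^{5/4}$ for models of this class \citep{GDM}. Thus barriers should be spaced further apart than the time a disturbance needs to cross them, and finite speed of propagation is of no use. Moreover, a typical barrier is no higher at its ends than in its middle, so a flat interface moving at constant speed need never wait at it. We need barriers which dip in the middle. These are the ones which hold more than the critical density.

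In Section~\ref{sec:polynomial} we prove $Z(n)\leq Cn^{1.93}$. We reveal the environment from left to right. A change in the last block revealed can be offset by extra particles sent in from the boundary, and these leave the law of the unrevealed part unchanged. This gives a martingale with small increments.

In Section~\ref{sec:barriers} we show that, if $Z(n)/n$ is unbounded, then at arbitrarily large scales a barrier with a dip of order $Z(n)$ exists with probability bounded below. Otherwise long barriers would be concave. The power bound would then make them nearly straight over many consecutive blocks. By independence, a single block would very likely contain a nearly straight barrier, contrary to the definition of $Z(n)$.

Let $v_*$ be the infimum of the speed limits which the odometer obeys at densities above $\rho_c$, and suppose that $v_*>0$. An interface which obeys a speed limit can never make up for lost time. Section~\ref{sec:speed} shows that a delay in one suitable space--time box improves the speed limit at a slightly smaller density. Section~\ref{sec:delay} produces the delay. If $Z(n)/n$ is unbounded, it comes from the dips. If $Z(n)/n$ is bounded, it comes from the randomness of the jumps, which creates crests that typical barriers cut off. The improvement does not depend on how close the speed limit is to $v_*$, and this is a contradiction.

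\subsection{Related work}

\subsubsection{Activated random walk}

\citet{Rolla} surveys the model. On $\Z$, \citet{HJJ} proved that the stationary density of the driven system on an interval converges to $\rho_c$, and \citet{Forien} gave a second proof. We use this theorem to identify one constant. \citet{JR} proved that the subcritical odometer has a stretched-exponential tail. \citet{JJM} proved that the stationary density is close to $\rho_c$ on logarithmically short intervals, and raised the problem of a power rate, which is what Section~\ref{sec:polynomial} needs. These results describe stable configurations and total numbers of jumps. They do not bound the rate of jumping at or above $\rho_c$.

\subsubsection{Parking}

\citet{CRS} proved that the particle--hole model stays active at its critical density. \citet{BP} determined the growth of its critical odometer, in discrete time, by comparison with the divisible sandpile. Identity \eqref{eq:identity} is a finite-interval form of their decomposition, and the self-bounding argument in Lemma~\ref{lem:routing} follows theirs.

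\subsubsection{Interfaces and passage times}

Lemma~\ref{lem:comparison} is the no-passing rule of \citet{Middleton}. Walking extra particles away without changing the law of what remains is the exact sampling idea of \citet{LL}. It plays the role of the statistical tilt symmetry of driven interfaces \citep{NF}. Union bounds over the odometer values at the ends of an interval appear in \citet{JJM}. The martingale in Section~\ref{sec:polynomial} is modeled on that of \citet{Kesten}, and the choice of scales in Section~\ref{sec:barriers} on the record scales of \citet{BSS}.

\subsection{Notation}

Intervals are intervals of integers. For $I=[a,b]$ let $|I|=b-a$, let $\partial I=\{a,b\}$, and let $I^\circ=I\setminus\partial I$. Write $\Delta f(x)=\frac12(f(x-1)+f(x+1))-f(x)$. The \textbf{chord} $\Lambda_If$ is the affine function equal to $f$ on $\partial I$. The function $G_If$ vanishes on $\partial I$ and solves $-\Delta G_If=f$ on $I^\circ$; for example $G_I1(x)=(x-a)(b-x)$. We drop $I$ when it is clear, and $\|\cdot\|$ is the maximum norm. Constants $c,C$ may depend on $\lambda$ and on parameters declared fixed. An event holds \textbf{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-k})$ for every $k$, where $n$ is the large parameter at hand.

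\section{Odometers and clocks}\label{sec:model}

In this section we build the dynamics and the barriers from one environment, so that they can be compared pathwise. We then bound the error made by replacing jumps with their means, and use the bound to level configurations.

\subsection{The environment}

Each site $x$ carries two independent Poisson processes on $(0,\infty)$: \textbf{jump points} of rate $1$ and \textbf{sleep points} of rate $\lambda$. For $k\geq0$, the $(k+1)$st jump point has an independent uniform sign $\xi_x(k)$. Let $s_x(k)$ indicate that a sleep point lies between the $k$th and $(k+1)$st jump points, the zeroth being $0$. We call $(s_x(k),\xi_x(k))$ the entry of index $k$, and put $R_x(k)=\sum_{j<k}\xi_x(j)$.

An \textbf{odometer} on $I$ is a function $w:I\to\{0,1,\ldots\}$. Performing the first $w(x)$ jumps from each $x$ turns $\eta:I^\circ\to\Z$ into
\[
	\eta^w=\eta+\Delta w+N^w\,,\qquad
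	N^w(x)=\tfrac12R_{x-1}(w(x-1))-\tfrac12R_{x+1}(w(x+1))\,.
\]
The odometer is \textbf{stable} for $\eta$ if $\eta^w(x)\leq s_x(w(x))$ on $I^\circ$. Raising $w(x)$ by one is a \textbf{legal} toppling if this inequality fails at $x$. Start from the values $g$ on $\partial I$ and zero inside, and topple legally in $I^\circ$ for as long as possible. Almost surely this ends, with a stable odometer $u_I^g(\eta)$.

Legal topplings never exceed a stable odometer which is at least as large on $\partial I$, because the first toppling to do so would not be legal. Hence $u_I^g(\eta)$ is the least stable odometer with end values at least $g$, and it is nondecreasing in $g$ and $\eta$. For $I'\subset I$, the same argument gives
\begin{equation}\label{eq:restriction}
	w\leq u_{I'}^{w|\partial I'}\ \text{ if $w$ is reached by legal topplings},\qquad
	w\geq u_{I'}^{w|\partial I'}\ \text{ if $w$ is stable}.
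\end{equation}

For the dynamics, give each site a \textbf{clock} $\tau_t(x)$ with $\tau_0(x)=0$, and let $U_t(x)$ count the jump points in $(0,\tau_t(x)]$. The clock runs at speed $\eta^{U_t}(x)$, except that it stands still while $\eta^{U_t}(x)=1$ and $\tau_t(x)$ is a sleep point. This is activated random walk started from the active configuration $\eta\geq0$. An initially sleeping particle corresponds to a sleep point at $0$. An \textbf{evolution on $I$} obeys this rule in $I^\circ$ and has prescribed clocks on $\partial I$. The process on $\Z$ is the increasing limit of the evolutions on $[-r,r]$ with stopped end clocks; see \citet{Rolla} for the infinite-volume dynamics.

\begin{lemma}\label{lem:comparison}
Consider two evolutions on $I$ with the same jump points and signs. Suppose that the second has at least as many initial particles at each site and no additional sleep points. If its clocks are ahead at some time, and stay ahead on $\partial I$, then they stay ahead on $I$. Moreover, if $w$ is stable and $U_t\leq w$ on $\partial I$, then $U_t\leq w$ on $I$.
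\end{lemma}

\begin{proof}
Suppose that the clocks are ordered and agree at $x$. The second evolution has made as many jumps from $x$ as the first and received at least as many, so its clock at $x$ is at least as fast. This proves the first claim. The number of particles at $x$ does not decrease between two jumps from $x$. A lone particle can therefore jump only if no sleep point lies between these jumps. Thus every jump is a legal toppling, which proves the second claim.
\end{proof}

The \textbf{block} of duration $T$ on $I$ is the evolution whose end clocks are moved to their $\lceil3T\rceil$th jump points at time zero and then stopped. It dominates every evolution with the same initial configuration whose ends make fewer than $3T$ jumps.

Let $\chi_\rho(x)=\lfloor\rho x\rfloor-\lfloor\rho(x-1)\rfloor$ for $0\leq\rho\leq1$. Call a configuration $\eta\geq0$ \textbf{$\rho$-flat} if the sum of $\eta-\rho$ over every interval lies in $[-2,2]$. Then $\|G_I(\eta-\rho)\|\leq|I|$. Translates of $\chi_\rho$ are $\rho$-flat, and so is $\chi_{\rho'}+\chi_{\rho-\rho'}$ for $\rho'\leq\rho$.

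\begin{lemma}\label{lem:free}
A block of duration $T$ with $|I|\leq2T$ and a flat initial configuration satisfies $\|U_T\|\leq CT$ w.o.p. The process on $\Z$ started from $\chi_\rho$ satisfies $U_T(x)\leq3T/2$ w.o.p. For a translation-invariant initial distribution with density $\rho<\infty$, the variables $U_T(0)/T$, $T\geq1$, are uniformly integrable and have mean at most $\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:comparison} we may delete all sleep points, so that the particles are independent walks. From any start, a walk makes at most $C\sqrt T$ jumps from $x$ in expectation. The $k$th moment of this count is thus at most $k!(C\sqrt T)^{k-1}$ times its mean. The initial particles contribute a total mean of at most $T\max\eta$, and each particle sent in from an end contributes at most $2$. Rosenthal's inequality gives the first two claims. For the third, $\E[U_T(0)\mid\eta]/T$ is an average of translates of $\eta(0)$, and the conditional variance of $U_T(0)$ is at most $C\sqrt T\,\E[U_T(0)\mid\eta]$.
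\end{proof}

\subsection{The routing error}

Let $M_I^w=G_IN^w$. The definition of $\eta^w$ gives
\begin{equation}\label{eq:identity}
	w=\Lambda w+G(\eta-\eta^w)+M^w\,.
\end{equation}
Summation by parts shows that $M^w(x)=\sum_{y\in I}R_y(w(y))\,c_x(y)$, where $c_x(y)=2(b-x)/|I|$ for $a<y<x$ and $c_x(y)=-2(x-a)/|I|$ for $x<y<b$. The remaining three coefficients are at most $2$ in absolute value.

A \textbf{stopping odometer} is one obtained by repeatedly choosing a site and reading its next sign. Each choice may depend on the signs already read and on variables independent of all signs. For example, $u_I^g(\eta)$ is a stopping odometer.

\begin{lemma}\label{lem:routing}
Let $w$ be a stopping odometer on an interval of length $n$. For $A\geq n$ and $\kappa\geq1$,
\[
	\P\bigl(\|w\|\leq A+2\|M^w\|,\ \|M^w\|>\kappa\sqrt{nA}\bigr)\leq Ce^{-c\kappa}\,.
\]
\end{lemma}

\begin{proof}
Fix $H$ and halt the procedure just before some site would exceed $H$. The sum of $R_y(w(y))$ over $k$ consecutive sites is then a martingale with at most $kH$ steps of size one. Azuma's inequality and dyadic chaining bound the largest partial sum, so
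$\P(\|w\|\leq H,\ \|M^w\|>t\sqrt{nH})\leq Ce^{-ct^2}$.
Take $H=4A$ to handle $\|w\|\leq4A$. If $H/2<\|w\|\leq H$ with $H=2^jA$ and $j\geq3$, then the event in the lemma also forces $\|M^w\|\geq H/8$. Its probability is then at most $C\exp\{-c\max(2^j,\kappa^22^{-j})\}$. Sum over $j$.
\end{proof}

\subsection{Leveling}

The \textbf{environment above $w$} consists of the points at each $x$ beyond the $w(x)$th jump point, translated back to the origin. An odometer $w'$ is stable for $\eta^w$ in this environment if and only if $w+w'$ is stable for $\eta$. If $w$ is a stopping odometer which reads only signs, then the environment above $w$ has the original law and is independent of the entries below $w$. Starting the clocks at the $w(x)$th jump points gives an evolution from $\eta^w$ in this environment. We call this \textbf{restarting} from $w$. By Lemma~\ref{lem:comparison}, if $U_t<w$ on $I$, then the restarted evolution dominates the original one from time $t$ on, for as long as it does so on $\partial I$.

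Let $\chi$ be a translate of $\chi_\rho$ and let $\ell$ be affine. To \textbf{level $\eta$ to $\chi$ at height $\ell$}, start from $\lceil\ell\rceil$ on $\partial I$ and topple sites $x\in I^\circ$ holding more than $\chi(x)$ particles. The result $p$ is the least odometer with these end values and $\eta^p\leq\chi$. It is nondecreasing in $\ell$, and it reads only signs.

\begin{lemma}\label{lem:level}
Let $|I|=n$, $A\geq n$ and $e=\kappa\sqrt{nA}$. Suppose that $f=\ell+G(\eta-\rho)$ satisfies $e\leq f\leq A$. With probability at least $1-Ce^{-c\kappa}$, we have $\eta^p=\chi$ and $\|p-f\|\leq e/2$.
\end{lemma}

\begin{proof}
We may assume that $\kappa\geq8$. The function $f'=\Lambda p+G(\eta-\chi)$ is within $n+1\leq e/4$ of $f$. By \eqref{eq:identity}, $p-M^p-f'=G(\chi-\eta^p)\geq0$. This function is harmonic wherever $p>0$, since $\eta^p=\chi$ there. It is at most $\|M^p\|$ where $p=0$. Hence $p\leq f'+2\|M^p\|$, and Lemma~\ref{lem:routing} gives $\|M^p\|\leq e/4$ with the stated probability. In that case $p\geq f'+M^p>0$, so $\eta^p=\chi$ and $p=f'+M^p$.
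\end{proof}

Leveling at several heights gives independent trials. Let $p_1\leq\cdots\leq p_J$ be leveling odometers for the same $\eta$ and $\chi$. Let $E_j$ be an event of the environment above $p_j$ which has probability at least $\theta$ and depends only on the entries of index at most $m$. Then
\begin{equation}\label{eq:trials}
	\P\bigl(\text{no $E_j$ occurs, and $p_j+m<p_{j+1}$ for all $j<J$}\bigr)\leq(1-\theta)^J\,.
\end{equation}
Indeed, $E_j$ is independent of the entries below $p_j$. These entries determine the earlier odometers and, when the gaps exceed $m$, the earlier events.

\section{A polynomial bound at the critical density}\label{sec:polynomial}

Let $X_n=\|u_{[0,n]}^0(\chi_{\rho_c})\|$, which is nondecreasing in $n$. Define
\[
	Z(n)=n+\min\{m:\P(X_n\leq m)\geq1/2\}\,.
\]
The trivial bound on $Z(n)$ has order $n^2$. In this section we improve it by a power. We first prove concentration for the configuration left by a full interval, and then compare its means at different scales.

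\begin{proposition}\label{prop:polynomial}
There is $C<\infty$ such that $Z(n)\leq Cn^{1.93}$ for every $n\geq1$.
\end{proposition}

If $\eta\geq1$ on $I^\circ$, then the law $\pi_I$ of the final configuration $\sigma=\eta^{u_I^g(\eta)}\in\{0,1\}^{I^\circ}$ depends on neither $\eta$ nor $g$. Indeed, all particles beyond one per site can first be walked out of $I^\circ$ by legal topplings which read only signs \citep{LL}. The density theorem of \citet{HJJ}, see also \citet{Forien}, states that under $\pi_I$,
\begin{equation}\label{eq:HJJ}
	|I|^{-1}\textstyle\sum_x\sigma(x)\longrightarrow\rho_c\quad\text{in probability as }|I|\to\infty\,.
\end{equation}
Write $u_I^g=u_I^g(1)$ in this section, and fix a small $\eps>0$. For $I\subset[-n,n]$ and $g\leq Cn^2$, identity \eqref{eq:identity} and Lemma~\ref{lem:routing} give, w.o.p.,
\begin{equation}\label{eq:full}
	\|u_I^g-\Lambda g-G_I(1-\sigma)\|\leq n^{1+\eps/4}|I|^{1/2}\,,\qquad\text{where }\sigma\sim\pi_I\,.
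\end{equation}

\begin{lemma}\label{lem:concentration}
Let $I=[-n,n]$ and $\sigma\sim\pi_I$. Then $\|G\sigma-\E G\sigma\|\leq n^{11/6+3\eps}$ w.o.p.
\end{lemma}

\begin{proof}
Let $m=\lceil n^{2/3}\rceil$, $e=n^{4/3+\eps}$ and $h=\lceil20en/m\rceil$. Write $u^\theta$ for $u_I^g$ with $g\equiv\theta$. By \eqref{eq:full} and a union bound, the environment is w.o.p.\ \emph{regular}: $u^\theta\leq7n^2$ for $\theta\leq5n^2$, and
\begin{equation}\label{eq:regular}
	\|u_{I'}^g-\Lambda_{I'}g\|\leq e\qquad\text{whenever $I'\subset I$, $|I'|\leq8m$ and $g\leq7n^2$}.
\end{equation}
Partition $I$ into consecutive intervals $S_1,S_2,\ldots$, each with between $m$ and $2m$ sites. Fix $i$ and let $r=\max S_i$.

\step1 We couple two environments.
Let $\omega$ be the first. If $r<n$, topple $n$ exactly $h$ times and walk the particles sent into $(r,n)$ until they reach $r$ or $n$. Let $p$ be the odometer of these moves, so that $p=0$ on $[-n,r]$ and $p(n)=h$. By \eqref{eq:identity} on $[r,n]$ and Lemma~\ref{lem:routing}, w.o.p.\
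\begin{equation}\label{eq:ramp}
	|p(y)-h(y-r)^+/(n-r)|\leq e\qquad\text{for all }y\,.
\end{equation}
If $r=n$, let $p=0$. Obtain $\omega'$ from the environment above $p$ by resampling $S_i$ independently. Then $\omega'$ has the original law and agrees with $\omega$ to the left of $S_i$. In each of $\omega$ and $\omega'$, the part to the right of $r$ is independent of both environments on $[-n,r]$.

\step2 We prove that $u^\theta(\omega')\leq u^{\theta+h}(\omega)$ for $\theta\leq4n^2$, if both environments are regular and \eqref{eq:ramp} holds.
Let $u=u^{\theta+h}(\omega)$. The topplings in $p$ are legal, so $u\geq p$. The odometer $u-p$ is stable for the configuration $1$ in the environment above $p$. Let $S^+$ consist of $S_i$ and its neighbors. In $\omega'$, with end values $\theta$, topple legally for as long as possible without exceeding $u-p$ outside $S^+$. Call the result $w$, and let $D=w-u+p$.

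It suffices to show that $D\leq0$. Indeed, at a site outside $S^+$ where $w=u-p$, the site and its neighbors use the same entries as for $u-p$, so $D\leq0$ makes $w$ stable there. It is stable at the other sites by construction. Thus $u^\theta(\omega')\leq w\leq u$.

Suppose that $D$ has a positive maximum at $x$. Then $x\in S^+\cap I^\circ$. Let $I'=[x-4m,x+4m]\cap I$. Apply \eqref{eq:restriction} and \eqref{eq:regular} to $w$ in $\omega'$ and to $u$ in $\omega$:
\[
	D(x)\leq\Lambda_{I'}(w-u)(x)+p(x)+2e\,.
\]
We have $w-u=D-p\leq D(x)$ everywhere, and $w-u=-h$ on $\partial I$. If $r=n$, then $n\in\partial I'$ has weight at least $1/2$ in the chord, so $D(x)\leq D(x)-h/2+2e$, which is false. If $r<n$, then $n-r\geq m$. Either a point of $\partial I$ or the point $x+4m\geq r+2m$ is an end of $I'$ with weight at least $1/2$. Since $x\leq r+1$, \eqref{eq:ramp} gives
\[
	D(x)\leq D(x)-\frac{mh}{2(n-r)}+\frac h{n-r}+4e<D(x)
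\]
for large $n$. This is again false.

\step3 We prove the lemma.
Fix $z\in I^\circ$. Let $\Theta$ be the least $\theta$ with $u^\theta(z)\geq3n^2$, truncated at $4n^2$. Step~2 gives $\Theta(\omega)\leq\Theta(\omega')+h$ w.o.p. Condition on both environments on $[-n,r]$ and use the symmetry between the two samples of $S_i$. It follows that the $i$th increment of the martingale $\E[\Theta\mid\omega|_{S_1\cup\cdots\cup S_i}]$ has $L^k$ norm at most $h+o(1)$, for every fixed $k$. There are $O(n^{1/3})$ increments, so Burkholder's inequality gives $|\Theta-\E\Theta|\leq n^{11/6+2\eps}$ w.o.p.

By \eqref{eq:full}, $\Theta\in[1.9n^2,3.1n^2]$ w.o.p. For $\theta<4n^2$ the events $\{\Theta\leq\theta\}$ and $\{u^\theta(z)\geq3n^2\}$ coincide. Apply \eqref{eq:full} with $\theta$ just above and just below the range found for $\Theta$. Since $\sigma$ has the same law for both values, $G(1-\sigma)(z)$ is w.o.p.\ within $Cn^{11/6+2\eps}$ of $3n^2-\E\Theta$. It is bounded by $n^2$, so the same holds for its mean. Take a union bound over $z$.
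\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:polynomial}]
By monotonicity it suffices to bound $Z(2n)$ when $n$ is a large power of two. Let $I=[-n,n]$ and $\bar u=\E G_I(1-\sigma)$, and define $\rho_n$ by $\bar u(0)=(1-\rho_n)n^2$.

\step1 We prove that $\|G(\sigma-\rho_c)\|\leq Cn^{1.92}$ w.o.p.
Let $e=2n^{11/6+3\eps}$. By \eqref{eq:full} and Lemma~\ref{lem:concentration}, $\|u_I^0-\bar u\|\leq e$ w.o.p. Let $r\in[n^{0.9},n/2]$ be a power of two and let $|z|\leq n-r$. By \eqref{eq:restriction}, $u_I^0$ lies on $I'=[z-r,z+r]$ between the odometers $u_{I'}^g$ with the deterministic end values $\lfloor\bar u-e\rfloor^+$ and $\lceil\bar u+e\rceil$. Apply \eqref{eq:full} and Lemma~\ref{lem:concentration} to these:
\[
	\bigl|\bar u(z)-\tfrac12(\bar u(z-r)+\bar u(z+r))-(1-\rho_r)r^2\bigr|\leq Ce\,.
\]
Solving on the grid $r\Z$ gives $|\bar u-(1-\rho_r)G1|\leq Ce(n/r)^2$ there. With $r=n/2$ this yields $|\rho_n-\rho_{n/2}|\leq Cn^{-1/6+3\eps}$. So $\rho_n$ converges to some $\rho$, and $|\rho_n-\rho|\leq Cn^{-1/6+3\eps}$. Now take $r$ within a factor two of $n^{0.96}$. Since $|\Delta\bar u|\leq1$, interpolating between grid points costs $Cr^2$. Hence $\|G(\sigma-\rho)\|\leq Cn^{1.92}$ w.o.p.\ for small $\eps$. Testing against smooth functions and using $0\leq\sigma\leq1$ shows that the average of $\sigma$ tends to $\rho$. By \eqref{eq:HJJ}, $\rho=\rho_c$.

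\step2 We bound $X_{2n}$.
Let $\chi=\chi_{\rho_c}(\cdot+n)$, let $g=\lceil n^{1.93}\rceil$, and let $w=u_I^g(\chi+1)$. Let $p$ be the odometer which walks one particle from each site out of $I^\circ$, so that $(\chi+1)^p=\chi$. By \eqref{eq:identity} and Lemma~\ref{lem:routing}, w.o.p.\
\[
	w-p=g+G(\chi-\sigma)+O(n^{1.6})\,,\qquad\sigma\sim\pi_I\,.
\]
By Step~1 this lies in $[0,2g]$. It is then a stable odometer for $\chi$ in the environment above $p$. Thus $X_{2n}\leq2g$ w.o.p.
\end{proof}

\section{Barriers}\label{sec:barriers}

We first show that a barrier of height comparable to $Z(n)$ exists with high probability above any configuration. We then find barriers which dip below their chords. The dip has the same order as the spacing between barriers, which is what makes the resulting delay a fixed fraction of the total time.

\begin{lemma}\label{lem:barrier}
Let $|I|=n$, let $\ell$ be affine, and suppose that $f=\ell+G(\eta-\rho_c)$ satisfies $0\leq f\leq A$. Let $y=\kappa(Z(n)+\sqrt{nA})$. With probability at least $1-C\exp(-c\kappa^{1/5})$, there is an odometer which is stable for $\eta$, at least $\ell$ on $\partial I$, and at most $f+y$ on $I$.
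\end{lemma}

\begin{proof}
Assume that $\kappa$ is large, and let $J=\lfloor\kappa^{1/5}\rfloor$ and $d=y/(J+1)$. For $1\leq j\leq J$, let $p_j$ level $\eta$ at height $\ell+jd$ to the translate of $\chi_{\rho_c}$ based at the left end of $I$. We have $\sqrt{n(A+y)}\leq2y/\sqrt\kappa$ and $Z(n)\leq d/4$. By Lemma~\ref{lem:level}, outside the stated probability all these levelings are exact and $\|p_j-f-jd\|\leq d/8$. Let $E_j$ be the event that $X_n\leq Z(n)$ in the environment above $p_j$. By \eqref{eq:trials}, some $E_j$ occurs except with probability $2^{-J}$. Add the corresponding stable odometer to $p_j$.
\end{proof}

\begin{proposition}[Barriers with a dip]\label{prop:dip}
Suppose that $Z(n)/n$ is unbounded. There are $\theta\in(0,1)$ and a sequence of $n$, along which $Z(n)/n\to\infty$, with the following property. Write $Z=Z(n)$. There are intervals $I_n'\subset I_n$ with $|I_n'|\geq\theta n$ and $|I_n|\leq n/\theta$, and an affine $\ell_n:I_n\to[0,Z/\theta]$, such that with probability at least $\theta$ some odometer $w$ on $I_n$ is stable for $\chi_{\rho_c}$ and satisfies
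\begin{equation}\label{eq:dip}
	w\leq Z/\theta\ \text{ on }I_n\,,\qquad w\geq\ell_n\ \text{ on }\partial I_n\,,\qquad w\leq\ell_n-\theta Z\ \text{ on }I_n'\,.
\end{equation}
\end{proposition}

\begin{proof}
\step1 We choose the scales.
Let $\phi(t)=\max\{t^{1/2},t^{1.95}\}$, so that $\phi(t)\geq t$ and $\phi(st)\leq\phi(s)\phi(t)$. Given $n_0$, let $n$ maximize $Z(r)/\phi(r/n_0)$ over $r\geq1$. The maximum exists by Proposition~\ref{prop:polynomial}. Then $Z(n)/n\geq Z(n_0)/n_0$, and
\begin{equation}\label{eq:scale}
	Z(r)\leq\phi(r/n)Z(n)\qquad\text{for all }r\geq1\,.
\end{equation}
We thus obtain a sequence of $n$ satisfying \eqref{eq:scale} and $Z(n)/n\to\infty$. Fix a large integer $K$. Let $u=u_{[0,Kn]}^0(\chi_{\rho_c})$, and let $W_n(y)=u(ny)/Z$, linearly interpolated.

\step2 We prove that $W_n$ is tight in $C([4,K-4])$.
By Lemma~\ref{lem:barrier} and \eqref{eq:scale}, $\|u\|\leq BZ$ with probability close to one when $B$ is large. For each power of two $s\leq n/3$, let $y_s=\kappa Z(s/n)^{1/4}$. Consider the intervals of length $2s$ or $3s$ with ends in $s\Z\cap[0,Kn]$. On each, consider the end values which are multiples of $\lceil y_s\rceil$ and at most $BZ+2y_s$. There are $O((n/s)^2)$ such choices. Apply Lemma~\ref{lem:barrier} to each, with $\ell$ equal to the chord plus $3s$. By \eqref{eq:scale} and $n\leq Z$, its error scale is at most $C\sqrt{B+\kappa}\,Z(s/n)^{1/2}$. So for $\kappa$ large the failure probabilities have a small sum over all choices and all $s$. Outside these failures, \eqref{eq:restriction} gives
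\[
	u\leq\Lambda_{I'}u+4y_s\qquad\text{on every such interval }I'\,.
\]
Let $x$ be an odd multiple of $s$ in $[3s,Kn-3s]$. The interval $[x-s,x+s]$ bounds $u(x)$ from above. The intervals $[x-3s,x]$ and $[x,x+3s]$, evaluated at $x-s$ and $x+s$, bound it from below. Together they give
\[
	|u(x)-u(x\pm s)|\leq\tfrac12\max_{z\in\{x-3s,\,x-s,\,x+s\}}|u(z+2s)-u(z)|+6y_s\,.
\]
Iterating from the largest $s$ downward bounds the increments of $u$ along $s\Z\cap[3n,Kn-3n]$ by $C(B+\kappa)Z(s/n)^{1/4}$. This is a uniform H\"older bound. Pass to a subsequence along which $W_n$ converges in law to $W$.

\step3 We prove that, for $K$ large, $W$ is not almost surely concave.
Suppose that it is. By \eqref{eq:scale}, $0\leq W\leq K^{1.95}$ with probability at least $1/2$. The slope of $W$ then varies by at most $CK^{0.95}$ on $[K/4,3K/4]$. Cut this range into intervals of length $k=\lfloor K^{0.02}\rfloor$. On one of them $W$ is within $Ck^2K^{-0.05}\leq CK^{-0.01}$ of an affine function. Discretizing the affine functions gives a deterministic such interval and a deterministic affine $\psi$ such that $|W-\psi|<1/100$ on it with probability at least $K^{-C}$.

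Realize $u$ in the environment above the odometer $p$ which levels $\chi_{\rho_c}$ to itself at height $Z$. Since $Z/n\to\infty$, Lemma~\ref{lem:level} gives $\|p-Z\|=o(Z)$ in probability. Let $\ell(x)=(1+\psi(x/n))Z$, which is at least $0.99Z$ on the relevant range. For large $n$, with probability at least $K^{-C}/2$, the stable odometer $p+u$ stays within $Z/50$ of $\ell$ over an interval of length $kn$.

This interval contains $\lfloor k/2\rfloor$ disjoint intervals of length $n$. For each of them, consider the event that it carries a stable odometer within $Z/50$ of $\ell$. These events are independent, so one of them has probability at least $(K^{-C}/2)^{1/\lfloor k/2\rfloor}\geq3/4$. On that interval, level $\chi_{\rho_c}$ at height $\ell-Z/25$ to the translate based at its left end. Subtracting the leveling odometer from the stable one leaves a stable odometer with values in $[0,Z/10]$. Hence $\P(X_n\leq Z/10)\geq3/4-o(1)$, and $Z\leq n+Z/10$. This contradicts $Z/n\to\infty$.

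\step4 We prove \eqref{eq:dip}.
The support of the law of $W$ contains a function $W_0$ which is not concave. Choose $y_1<y_2$ and $\eps>0$ such that $W_0$ lies at least $4\eps$ below its chord over $[y_1,y_2]$ on some subinterval. Let $I_n=[\lfloor ny_1\rfloor,\lfloor ny_2\rfloor]$, and let $\ell_n$ have the end values $(W_0(y_i)-\eps)^+Z$. With probability bounded below, $\|W_n-W_0\|<\eps/2$. Then $w=u|_{I_n}$ satisfies \eqref{eq:dip} for small $\theta$.
\end{proof}

\section{Speed limits}\label{sec:speed}

Call $v>0$ \textbf{admissible at $\rho$} if the process on $\Z$ started from $\chi_\rho$ satisfies $U_T(0)\leq vT$ w.o.p.\ as $T\to\infty$. By Lemma~\ref{lem:free}, $3/2$ is admissible at every $\rho\leq1$. In this section we show that an admissible speed limits the odometer locally and at all times. We then show that a delay in one block lowers the admissible speed.

Throughout the section, fix $\rho_c<\rho^*<\rho_1\leq1$ and $0<v_1<v\leq2$, with $v_1$ admissible at $\rho_1$. Let $b(T)=\lceil T^{0.507}\rceil$.

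\begin{lemma}[Local speed limit]\label{lem:speed}
Fix $\eps>0$. Consider a block of duration $T$ on an interval of length at most $2T$, started from a $\rho$-flat configuration with $\rho\leq\rho^*$. Then, w.o.p.\ and uniformly in these choices, for all $0\leq t\leq t'\leq T$ and all $x$ at distance more than $b(T)$ from the ends,
\begin{equation}\label{eq:speed}
	U_{t'}(x)\leq\max_{|y-x|\leq b(T)}U_t(y)+v_1(t'-t)+\eps T\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $b=b(T)$. By Lemma~\ref{lem:free}, $\|U_T\|\leq C_0T$ w.o.p. Fix $x$, a height $a\in[0,C_0T+\eps T]$ and a duration $s\in(0,T+\eps T]$, the last two being multiples of $\eps T$. On $[x-b,x+b]$, level the initial configuration to $\chi_{\rho_1}(\cdot-x)$ at the constant height $a+\eps T+(\rho_1-\rho)b^2$. Since $b^{3/2}\leq T^{0.8}$, Lemma~\ref{lem:level} shows that w.o.p.\ the leveling is exact and
\[
	p(y)=a+\eps T+(\rho_1-\rho)(y-x)^2+O(T^{0.9})\,.
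\]
In particular $p>a$ everywhere, $p(x)\leq a+2\eps T$, and $p(x\pm b)>C_0T$. Restart from $p$ with stopped end clocks. This evolution is dominated in law by the process on $\Z$ from $\chi_{\rho_1}$, so w.o.p.\ it makes at most $v_1s$ jumps from $x$ in time $s$.

These events hold simultaneously for all $O(T)$ choices of $(x,a,s)$. Given $t$ and $t'$, round the maximum in \eqref{eq:speed} up to $a$, and round $t'-t$ up to $s$. Lemma~\ref{lem:comparison} gives $U_{t'}(x)\leq a+2\eps T+v_1s$. This is \eqref{eq:speed} with $5\eps$ in place of $\eps$.
\end{proof}

The \textbf{core} of $[x-N,x+N]$ is the set $\{y:|y-x|\leq N/4\}$. Say that $(\rho,N,T)$ \textbf{gains $g$ with probability $\alpha$} if the block of duration $T$ on $[-N,N]$ started from $\chi_\rho$ satisfies
\[
	\P\bigl(U_T\leq(v-g)T\text{ on the core}\bigr)\geq\alpha\,.
\]
The next lemma stacks $J$ such blocks. A small decrease in density pays for a convex ceiling, which keeps the exterior from interfering.

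\begin{lemma}\label{lem:stack}
Fix $g\in(0,v)$. Suppose that $(\rho,N,T)$ gains $g'\in[0,g]$ with probability $\alpha$, where $\rho\leq\rho^*$ and $T^{0.51}\leq N\leq g^2TJ^{-3}$. Let $T'=JT$, and suppose that $\rho'=\rho-32gT'/N^2>0$. Let $U$ be a block of duration $T'$ on an interval of length at most $2T'$, started from a $\rho'$-flat configuration. Suppose that $I=[x-N,x+N]$ is at distance more than $b(T')$ from its ends. Then
\begin{equation}\label{eq:stack}
	U_{T'}(y)\leq\bigl(v-\alpha g'+40gJ^{-1/4}\bigr)T'\qquad\text{for all }|y-x|\leq NJ^{-1/8}\,,
\end{equation}
except with probability $Ce^{-c\sqrt J}+JO(T^{-k})$ for every $k$. Here $c$ and $C$ are universal.
\end{lemma}

\begin{proof}
Assume that $J$ is large. Let $D=32gT'=(\rho-\rho')N^2$ and $e=gTJ^{-1/2}$. Let $p_\beta$ level the initial configuration on $I$ to $\chi_\rho(\cdot-x)$ at the constant height $\beta$. We use the heights $\beta_0=D+3e$ and
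\[
	\beta_{j+1}=\beta_j+3e+\begin{cases}(v-g')T&\text{if round $j$ is good},\\ vT&\text{otherwise},\end{cases}
\]
where good rounds are defined in Step~2.

\step1 We record two estimates.
At most $(J+1)^2$ heights can occur, all of them at most $CT'$, and $e\geq\sqrt J\sqrt{NT'}$. By Lemma~\ref{lem:level}, except with probability $Ce^{-c\sqrt J}$, all the levelings are exact and
\begin{equation}\label{eq:bowl}
	|p_\beta(y)-\beta+D-D(y-x)^2/N^2|\leq e\,.
\end{equation}
By Lemma~\ref{lem:speed}, w.o.p.\
\begin{equation}\label{eq:cap}
	U_t\leq vt+gT'\qquad\text{on $I$, for all }t\leq T'\,.
\end{equation}

\step2 We define the rounds and count the good ones.
Write $p_j=p_{\beta_j}$. Round $j$ is the time interval $[jT,(j+1)T]$. Call it \emph{proper} if $p_j$ levels exactly, $U_{jT}<p_j$ on $I$, and $U_{(j+1)T}<p_j+3T$ on $\partial I$. Call it \emph{good} if it is not proper or if $U_{(j+1)T}\leq p_j+(v-g')T$ on the core.

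Condition on the evolution up to time $jT$ and on the signs read by $p_j$. If the first two requirements for a proper round hold, then the environment above $p_j$ has its original law. The block of duration $T$ restarted from $p_j$ is then a copy of the block in the hypothesis, and it dominates $U$ during a proper round. So each round is good with conditional probability at least $\alpha$. By Azuma's inequality, at least $(\alpha-J^{-1/4})J$ rounds are good, except with probability $e^{-c\sqrt J}$. Apply also Lemma~\ref{lem:speed} to the restarted blocks, with $\eps=v-v_1$. Except with probability $JO(T^{-k})$, every proper round satisfies $U_{(j+1)T}\leq p_j+vT$ on the core.

\step3 We prove \eqref{eq:stack} on these events.
Outside the core, \eqref{eq:bowl} and \eqref{eq:cap} give
\[
	p_j>(v-g)jT+D/16\geq vjT+gT'\geq U_{jT}\qquad\text{for all }j\leq J\,.
\]
They also give $U_{(j+1)T}<p_j+3T$ on $\partial I$. On the core, $U_0=0<p_0$. If $U_{jT}<p_j$ there, then round $j$ is proper. By \eqref{eq:bowl}, $p_{j+1}-p_j\geq\beta_{j+1}-\beta_j-2e$, so Step~2 gives $U_{(j+1)T}<p_{j+1}$. Thus $U_{T'}<p_J$ on $I$. For $|y-x|\leq NJ^{-1/8}$,
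\[
	p_J(y)\leq vT'-(\alpha-J^{-1/4})g'T'+(3J+4)e+DJ^{-1/4}\,,
\]
which implies \eqref{eq:stack}.
\end{proof}

\begin{proposition}\label{prop:boost}
There is a universal $\eps_0>0$ with the following property. Let $g\in(0,v)$. Suppose that, for arbitrarily large $T$, some triple $(\rho,N,T)$ with $\rho_c<\rho\leq\rho^*$ gains $g$ with probability $1/2$ and satisfies
\begin{equation}\label{eq:shape}
	T^{0.51}\leq N\leq\eps_0g^2T\,,\qquad gT\leq\eps_0(\rho-\rho_c)N^2\,.
\end{equation}
Then $v-g/8$ is admissible at some density larger than $\rho_c$.
\end{proposition}

\begin{proof}
Let $J_0$ be a large universal integer and let $\eps_0=J_0^{-3}$. Take a triple $(r_0,N_0,T_0)$ as in the statement, with $T_0$ large. Define
\[
	J_k=2^kJ_0\,,\qquad T_{k+1}=J_kT_k\,,\qquad N_{k+1}=\lceil J_k^{2/3}N_k\rceil\,,\qquad r_{k+1}=r_k-32gT_{k+1}/N_k^2\,.
\]
The inequalities $T_k^{0.51}\leq N_k\leq g^2T_kJ_k^{-3}$ persist. The decrements $r_k-r_{k+1}$ shrink by at least a factor two at each step, so $r_k\geq(r_0+\rho_c)/2$ by \eqref{eq:shape}.

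Suppose that $(r_k,N_k,T_k)$ gains $g_k$ with probability $\alpha_k$. Apply Lemma~\ref{lem:stack} at $O(J_k)$ centers, chosen so that the intervals in \eqref{eq:stack} cover the core of $[-N_{k+1},N_{k+1}]$. Then $(r_{k+1},N_{k+1},T_{k+1})$ gains
\[
	g_{k+1}=\alpha_kg_k-40gJ_k^{-1/4}\qquad\text{with probability }\alpha_{k+1}=1-1/J_k\,.
\]
Starting from $g_0=g$ and $\alpha_0=1/2$, we get $g_k\geq g/4$ for every $k$.

Let $r=\rho_c+(r_0-\rho_c)/4$, and consider the process on $\Z$ started from $\chi_r$. For $t\in[T_{k+1},T_{k+2}]$, let $J=\lceil t/T_k\rceil$ and $T'=JT_k$. Since $J\leq J_kJ_{k+1}$, for large $k$ we have $N_k\leq g^2T_kJ^{-3}$ and $r'=r_k-32gT'/N_k^2>r$. By Lemmas~\ref{lem:comparison} and~\ref{lem:free}, the process is w.o.p.\ dominated by the block of duration $T'$ on $[-\lfloor T'\rfloor,\lfloor T'\rfloor]$ started from $\chi_r+\chi_{r'-r}$. Lemma~\ref{lem:stack} gives $U_t(0)\leq(v-g/8)t$ for large $k$. The failure probability is smaller than every power of $t$, because $J\geq2^k$ while $\log t=O(k^2)$.
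\end{proof}

\section{The delay}\label{sec:delay}

Let
\[
	v_*=\inf\{v:\text{$v$ is admissible at some }\rho\in(\rho_c,1]\}\leq3/2\,.
\]
In this section we prove that $v_*=0$ and deduce Theorem~\ref{thm:main}. The main point is that the gain in the next proposition is chosen before the speed $v$.

\begin{proposition}\label{prop:gain}
Suppose that $v_*>0$. There is $g\in(0,v_*)$ such that the hypothesis of Proposition~\ref{prop:boost} holds for every choice of $\rho^*,\rho_1,v_1,v$ as in Section~\ref{sec:speed}.
\end{proposition}

Note that $v_*<v\leq2$ for every such choice. We treat two cases, according to whether $Z(n)/n$ is bounded.

\subsection{Waiting at a dip}

\begin{proof}[Proof of Proposition~\ref{prop:gain} when $Z(n)/n$ is unbounded]
Take $\theta$ and the sequence of $n$ from Proposition~\ref{prop:dip}, and write $Z=Z(n)$. Fix a large integer $K$, and then $J$ so large that $(4K/\theta)(1-\theta)^J\leq1/4$. Let
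\[
	H=\frac{4Z}\theta\,,\qquad T=\frac{JH}v\,,\qquad N=Kn\,,\qquad\rho=\rho_c+\frac{\theta^3Z}{n^2}\,,\qquad g=\frac{\theta^2v_*}{16J}\,.
\]
Then $gT\leq\theta Z/4$, so the last inequality in \eqref{eq:shape} holds if $K^2\geq1/(\eps_0\theta^2)$. The others hold for large $n$, because $Z/n\to\infty$ and $Z\leq Cn^{1.93}$. For the same reasons, $\rho\to\rho_c$ and $b(T)=o(n)$. Let $U$ be the block of duration $T$ on $[-N,N]$ started from $\chi_\rho$.

\step1 We find a dip above every part of the core.
Choose at most $4K/\theta$ translates of $I_n$ inside $[-N/2,N/2]$ so that the middle halves of the corresponding translates of $I_n'$ cover the core. Fix one, and keep the notation $I_n,I_n',\ell_n$ for the translated objects. For $1\leq j\leq J$, let $p_j$ level $\chi_\rho$ on $I_n$ at height $jH-\ell_n$ to the corresponding translate of $\chi_{\rho_c}$. We have $0\leq(\rho-\rho_c)G1\leq\theta Z/4$ on $I_n$. By Lemma~\ref{lem:level}, with probability $1-o(1)$ the levelings are exact and
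\[
	-o(Z)\leq p_j-(jH-\ell_n)\leq\theta Z/4+o(Z)\,.
\]
In particular $p_j+Z/\theta<p_{j+1}$. By \eqref{eq:trials}, except with probability $(1-\theta)^J+o(1)$, the environment above some $p_j$ contains an odometer $w$ as in \eqref{eq:dip}. Then $p_j+w$ is stable for $\chi_\rho$, and
\begin{equation}\label{eq:lifted}
	p_j+w\geq jH\ \text{ on }\partial I_n\,,\qquad p_j+w\leq jH-\theta Z/2\ \text{ on }I_n'\,.
\end{equation}
With probability at least $3/4-o(1)$, this happens for all the translates, with $j$ depending on the translate.

\step2 We show that the delay is never recovered.
Apply Lemma~\ref{lem:speed} with an error $\eps T\leq\theta Z/8$; here $\eps$ does not depend on $n$. Let $t=(jH-\theta Z/8)/v$. By \eqref{eq:speed} from time zero, $U_t\leq jH$ on $\partial I_n$. Lemma~\ref{lem:comparison} and \eqref{eq:lifted} give $U_t\leq jH-\theta Z/2$ on $I_n'$. Now use \eqref{eq:speed} between times $t$ and $T$. On the middle half of $I_n'$,
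\[
	U_T\leq jH-\frac{\theta Z}2+v(T-t)+\frac{\theta Z}8=vT-\frac{\theta Z}4\leq(v-g)T\,.
\]
Thus $(\rho,N,T)$ gains $g$ with probability $1/2$ for large $n$.
\end{proof}

\subsection{Cutting off crests}

When $Z(n)\leq Cn$, the routing error over a height $H\gg n$ is much larger than $Z(n)$. On that scale, typical barriers replace the interface by its convex minorant. The next lemma shows that doing so repeatedly causes a linear drift.

\begin{lemma}\label{lem:minorant}
Let $K=\lceil J^{2/3}\rceil$. Let $B_0,\ldots,B_{J-1}$ be independent Brownian bridges on $[-K,K]$ with variance parameter $4$. Let $\varphi_0$ be a convex function on $\{-K,\ldots,K\}$ which vanishes at $\pm K$, and let $\varphi_{j+1}$ be the greatest convex minorant of $\varphi_j-B_j$ on this set. There is a universal $c_1\in(0,1)$ such that, uniformly in $\varphi_0$,
\[
	\P\bigl(\varphi_J<-c_1J\text{ on }[-K/2,K/2]\bigr)\longrightarrow1\qquad\text{as }J\to\infty\,.
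\]
\end{lemma}

\begin{proof}
Every $\varphi_j$ is convex and vanishes at $\pm K$, so $\varphi_J\leq\frac14\min\varphi_J$ on $[-K/2,K/2]$. It therefore suffices to show that $\min\varphi_J\leq-cJ$ with probability tending to one. All sums $B_i+\cdots+B_j$ are uniformly $O(\sqrt{JK})=o(J)$ in probability, and $\varphi_{j+1}\leq\varphi_j-B_j$. So we are done if $\min\varphi_j\leq-K^2/100$ for some $j$.

If $\min\varphi_j>-K^2/100$, then the slope of $\varphi_j$ varies by at most $K/25$ over $[-K/2,K/2]$. Thus $\Delta\varphi_j\leq1$ at no fewer than $K/2$ points. At each of these, $\Delta B_j\geq2$ with probability at least $c$, and then $\varphi_{j+1}\leq\varphi_j-B_j-1$ there. Hence, with conditional probability at least $c'$, the spatial average of $\varphi_j-B_j-\varphi_{j+1}\geq0$ is at least $c'$. Summing over $j$ shows that the spatial average of $\varphi_J$ is at most $-c''J$ with probability tending to one, unless the first case occurs.
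\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain} when $Z(n)/n$ is bounded]
Fix an integer $L\geq6$ with $L^2\geq5/\eps_0$. We then choose large integers $J$, $B$ and $Q$, in this order, and finally let $n\to\infty$. Let $K=\lceil J^{2/3}\rceil$ and
\[
	H=Qn\,,\quad S=\sqrt Q\,n\,,\quad T=\frac{JH}v\,,\quad N=LKn\,,\quad\rho=\rho_c+\frac{c_1JS}{10K^2n^2}\,,\quad g=\frac{c_1v_*}{2\sqrt Q}\,.
\]
Then $gT\leq c_1JS/2\leq\eps_0(\rho-\rho_c)N^2$, and $g^2T\geq c_1^2v_*^2Jn/8$. So \eqref{eq:shape} holds once $J$ and $n$ are large. Let $U$ be the block of duration $T$ on $[-N,N]$ started from $\chi_\rho$. The middle halves of at most $L$ translates of $I=[-Kn,Kn]$, all inside $[-N/2,N/2]$, cover the core. It suffices to show that $U_T\leq vT-c_1JS/2$ on the middle half of each, with probability at least $1-1/(2L)$. We treat $I$ itself; the translates are identical.

\step1 We define a sequence of ceilings.
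Let $\Xi_j=M_I^{jH}$ be the routing error of the constant odometer $jH$. By Donsker's theorem, the functions $B_j=(\Xi_{j+1}-\Xi_j)(n\,\cdot)/S$ converge in law, uniformly on $[-K,K]$, to the bridges of Lemma~\ref{lem:minorant}. Let
\[
	q=(\rho-\rho_c)G_I1\in[0,c_1JS/10]\,,\qquad e=c_1S/10\,.
\]
Let $\varphi_0(i)=-q(in)/S$, define $\varphi_j$ as in that lemma, and interpolate linearly. For $J$ large, with probability close to one, $\varphi_J\leq-c_1J$ on $[-K/2,K/2]$ and $\|\Xi_J\|\leq c_1JS/10$. It therefore suffices to prove, with probability close to one, that
\begin{equation}\label{eq:ceiling}
	U_{jH/v}(x)\leq jH+\Xi_j(x)+q(x)+S\varphi_j(x/n)+je\qquad(x\in I,\ 0\leq j\leq J)\,.
\end{equation}
Choose $B$ so that $\|\Xi_j\|+\|q\|+S\|\varphi_j\|+Je\leq BS/2$ for all $j$, with probability close to one. This choice does not depend on $Q$.

\step2 We construct barriers between points of $n\Z$.
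Let $I'\subset I$ have its ends in $n\Z$, let $1\leq j\leq J$, and let $\ell$ be affine with end values in $jH+(\frac e4\Z\cap[-2BS,2BS])$. The number of these choices does not depend on $Q$ or $n$. We claim that for $Q$ large, with probability close to one, each choice admits an odometer on $I'$ which is stable for $\chi_\rho$, at least $\ell$ on $\partial I'$, and at most
\begin{equation}\label{eq:between}
	\ell+(\Xi_j+q)-\Lambda_{I'}(\Xi_j+q)+e/2\,.
\end{equation}
Let $k=jH-\lceil4BS\rceil$, which is positive for large $Q$, and let $\eta=(\chi_\rho)^k$ be the result of the constant odometer $k$. Then
\[
	G_{I'}(\eta-\rho_c)=(M_I^k+q)-\Lambda_{I'}(M_I^k+q)+O(Kn)\,.
\]
By Lemma~\ref{lem:routing}, $\|M_I^k-\Xi_j\|$ is of order $\sqrt{KnBS}$ in probability. Apply Lemma~\ref{lem:barrier} to $\eta$ in the environment above $k$, with $\ell-k$ in place of $\ell$ and $A=8BS$. Its error scale is $O(Kn+\sqrt{KnBS})$, because $Z(2Kn)\leq CKn$. All these errors are $o(e)$ as $Q\to\infty$. This proves the claim.

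\step3 We prove \eqref{eq:ceiling} by induction.
For $j=0$ it holds because $-q$ is convex. Suppose that it holds for $j$. Apply Lemma~\ref{lem:speed} with error at most $e/8$. Since $b(T)=o(n)$, Donsker's theorem shows that the right side of \eqref{eq:ceiling} varies by at most $e/8$ over distances $b(T)$, with probability tending to one. Hence, for integers $|i|<K$ and $x=in$,
\[
	U_{(j+1)H/v}(x)\leq(j+1)H+\Xi_{j+1}(x)+q(x)+S(\varphi_j-B_j)(i)+je+e/4\,.
\]
For $i=\pm K$, where $\Xi$, $q$, $\varphi_j$ and $B_j$ vanish, the same bound follows from \eqref{eq:speed} started at time zero.

Let $i<i'$ be consecutive points at which $\varphi_{j+1}=\varphi_j-B_j$, and let $I'=[in,i'n]$. Then $\varphi_{j+1}$ is affine between $i$ and $i'$. Round the last display at the two ends of $I'$ up to the values allowed in Step~2, at a cost of $e/4$. Lemma~\ref{lem:comparison} bounds $U_{(j+1)H/v}$ on $I'$ by \eqref{eq:between} with $j+1$ in place of $j$. The chord of $\Xi_{j+1}+q$ cancels, and we obtain \eqref{eq:ceiling} for $j+1$ on $I'$. These intervals cover $I$.
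\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step1 We prove that $v_*=0$.
Otherwise, take $g$ from Proposition~\ref{prop:gain}. Choose $v_1<v<\min\{2,v_*+g/8\}$ with $v_1$ admissible at some $\rho_1>\rho_c$, and choose $\rho^*\in(\rho_c,\rho_1)$. By Proposition~\ref{prop:boost}, $v-g/8<v_*$ is admissible at a density larger than $\rho_c$. This contradicts the definition of $v_*$.

\step2 We pass to ergodic initial distributions.
Let $\eps>0$. By Step~1, some $v\leq\eps$ is admissible at some $\rho\in(\rho_c,1]$. Let $\delta=(\rho-\rho_c)/2$, and let $\eta$ be translation-ergodic with density $\rho'\leq\rho_c+\delta$. By Lemma~\ref{lem:comparison} we may assume that all its particles are active.

Fix $L$ and let $N=\lceil L\sqrt t\rceil$. On $[-N,N]$, level $\eta$ to $\chi_\rho$ at the constant height $\beta=(\rho-\rho')N^2+\eps t$. The ergodic theorem gives $\|G(\eta-\rho')\|=o(t)$ almost surely. By Lemma~\ref{lem:level}, with probability tending to one the leveling is exact and
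\[
	p(y)=\eps t+(\rho-\rho')y^2+o(t)\,.
\]
By Lemma~\ref{lem:free} and Markov's inequality, $U_t(\pm N)<\beta$ except with probability $2/(\delta L^2)$. In that case $U$ is dominated up to time $t$ by the evolution restarted from $p$ with stopped end clocks. This evolution makes at most $vt$ jumps from the origin w.o.p. Therefore
\[
	\limsup_{t\to\infty}\P\bigl(U_t(0)>3\eps t\bigr)\leq\frac2{\delta L^2}\,.
\]
Let $L\to\infty$. The uniform integrability in Lemma~\ref{lem:free} gives $\limsup_t\E U_t(0)/t\leq3\eps$, which proves \eqref{eq:main}.
\end{proof}

\end{document}
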